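\documentclass[aps,prl,twocolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Pm}{\mathbf{P}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\stmt}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\pf}{\smallskip\noindent\emph{Proof.} }

\begin{document}

\title{Level Repulsion in the Localized Phase of L\'evy Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far below the mean level spacing the eigenvalues of L\'evy matrices remain
uncorrelated in the localized phase. For every tail exponent $\mu<1$ and every energy beyond the
mobility edge, we prove that the mean number of pairs of levels closer than $\omega=N^{-a}$, $a>1$,
has its Poisson value above the scale $N^{-1/s(E)}$ and is smaller by a power of $N$ below it.
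The exponent $s(E)\in(\mu,1)$ solves a closed equation whose case $s=1$ is the known equation for the
mobility edge. The same exponent fixes the tails of the localized eigenvectors. It follows that the
smallest gaps violate Poisson statistics wherever $s>1/2$, which is the whole localized phase for
$\mu\ge1/2$. For $\mu<1/2$ the Poisson mean number of gaps of order $N^{-2}$ is recovered at high energy.
\end{abstract}

\maketitle

The statistics of neighboring eigenvalues is a standard diagnostic of Anderson localization.
Extended states repel each other as in the Gaussian orthogonal ensemble (GOE), while localized states
have independent energies~\cite{minami}. In a finite sample this independence has a limit: two localized
states always overlap a little, and their levels repel once they are close enough. On a lattice the
corresponding distance is exponentially small in the linear size. In models of infinite effective
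dimension, where any two of the $N$ sites are about $\ln N$ steps apart, one expects a power of $N$.
The repulsion can then be visible in the spectrum of a typical sample.

L\'evy matrices (LMs), whose independent entries have power-law tails with exponent $1+\mu$, are a natural
place to compute this power. They were introduced by Cizeau and Bouchaud~\cite{CB}, and their density of
states is known rigorously~\cite{BAG,BDG,BCC}. Tarquini, Biroli, and Tarzia~\cite{TBT} found a closed
equation for the mobility edge, which exists for $\mu<1$. They argued that on the scale $1/N$ the
statistics is GOE below the edge and Poisson above it. GOE statistics has since been proved for
$1<\mu<2$, and at small energy for almost every $\mu$~\cite{ALY}. After partial results on
localization~\cite{BG}, Aggarwal, Bordenave, and Lopatto~\cite{ABL} proved that the imaginary part of the
limiting resolvent vanishes beyond the largest solution $E^\star$ of the mobility edge equation.

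Finer properties of the localized phase have been studied heuristically and numerically. For eigenvectors
of LMs, Monthus~\cite{monthus} predicted a linear multifractal spectrum by a strong disorder expansion.
Spectra of this form also appear for the Anderson model on trees and random graphs~\cite{deluca,TM}.
On random graphs, Garc\'ia-Mata \emph{et al.}~\cite{GM1,GM2} found numerically that the threshold of this
spectrum also governs the decay of level repulsion with $N$. Here we prove such a relation for LMs and
compute the exponent exactly, at all energies $|E|>E^\star$.

We consider $N\times N$ real symmetric matrices $H$ with independent entries $h_{ij}=d_{ij}\zeta_{ij}$,
$i\le j$, and $0<\mu<1$. The $\zeta_{ij}$ are standard Gaussians, independent of the scales $d_{ij}>0$.
The variables $N^{1/\mu}d_{ij}$ have a common fixed law, with a finite first inverse moment and
$\Pb(N^{1/\mu}d_{ij}>x)\sim x^{-\mu}/\Ex|\zeta|^\mu$. The density of an entry then has tails
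\[
P(h)\simeq\frac{\mu}{2N|h|^{1+\mu}}\, .
\]
This class contains the L\'evy stable laws and the Student laws. We write $\lambda_n$ and $\psi_n$ for the
eigenvalues and normalized eigenvectors.

We first define the exponent. For $|E|>E^\star$ the self-energy is, up to sign, a real stable variable
$S_E$ of index $\mu/2$. The density of states $\rho(E)$ is the density of $E+S_E$ at the origin. Set
$\ell(E)=\pi^{-1}\int_0^\infty k^{\mu-1}\,\Ex\,e^{ik(E+S_E)}\de k$ and
$K_t=\frac\mu2\Gamma(\frac{t-\mu}2)\Gamma(1-\frac{t+\mu}2)$. Let $\Lambda_E(t)$ be the larger root of
\begin{multline}\label{eq:Lambda}
\Lambda^2-2K_t\sin\tfrac{\pi\mu}2\,\Re\ell(E)\,\Lambda\\
+K_t^2\left(\sin^2\tfrac{\pi\mu}2-\sin^2\tfrac{\pi t}2\right)|\ell(E)|^2=0\, .
\end{multline}
This transfer eigenvalue was computed in Refs.~\cite{TBT,ABL}, and the mobility edge is given by
$\Lambda_E(1)=1$. For $|E|>E^\star$ the equation
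\begin{equation}\label{eq:s}
\Lambda_E(s)=1
\end{equation}
has a unique solution $s(E)$ in $(\mu,1)$. It is continuous, and tends to $1$ at the mobility edge and to
$\mu$ as $|E|\to\infty$.

Our main result concerns close pairs of levels. Let $I$ be a compact interval in $\{|E|>E^\star\}$. Let
$\mathcal N(\omega)$ count the ordered pairs $n\ne m$ with $\lambda_n\in I$ and
$|\lambda_n-\lambda_m|\le\omega$. The ratio
\[
\mathcal C(\omega)=\frac{\Ex\,\mathcal N(\omega)}{2\omega N^2\int_I\rho(E)^2\de E}
\]
compares its mean with the value for independent levels.

\stmt{Theorem 1} \emph{For $\omega=N^{-a}$ and $N\to\infty$,}
\begin{equation}\label{eq:main}
\begin{aligned}
\mathcal C(\omega)&\to1 &&\text{if }\ 1<a<\min_{E\in I}1/s(E),\\
\mathcal C(\omega)&\le N^{-c} &&\text{if }\ a>\max_{E\in I}1/s(E),
\end{aligned}
\end{equation}
\emph{for some $c>0$. Both statements are uniform for $a$ in compact subsets of the given ranges.}
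\smallskip

Taking $I$ short shows that level repulsion at energy $E$ sets in at the scale $N^{-1/s(E)}$. This scale
approaches the mean spacing as $E$ approaches the mobility edge.

Theorem 1 divides the localized phase in two. Independent levels have their smallest gap at the scale
$N^{-2}$. If $s>1/2$ on $I$, apply the second line of Eq.~(\ref{eq:main}) with $a$ slightly below $2$ and
use Markov's inequality. With probability tending to one, \emph{all} gaps in $I$ then exceed $N^{-2+c'}$
for some $c'>0$, so the Poisson law fails in a typical sample. Since $s>\mu$, this happens at every
localized energy when $\mu\ge1/2$. If instead $s<1/2$ on $I$, then $\Ex\,\mathcal N(x/N^2)$ tends to its
Poisson value $2x\int_I\rho^2$. For $\mu<1/2$ both regimes occur, and their boundary is given by
$\Lambda_E(1/2)=1$.

We next turn to the eigenvectors, whose tails produce the repulsion.

\stmt{Theorem 2} \emph{For every $\eps>0$ there is $c>0$ such that, apart from a set of indices of mean
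size at most $N^{1-c}$, the following holds for all $\lambda_n\in I$, with $s=s(\lambda_n)$:}
\begin{gather}
\sum_k|\psi_n(k)|^{s+\eps}\le N^\eps,\label{eq:up}\\
\#\{k:|\psi_n(k)|\ge N^{-1/s-\eps}\}\ge N^{1-\eps}.\label{eq:low}
\end{gather}

By H\"older's inequality, the participation ratios of these eigenvectors are
$\sum_k|\psi_n(k)|^{2q}=N^{\max(0,1-2q/s)+O(\eps)}$ for every $q>0$. This is the linear form proposed in
Ref.~\cite{monthus}. The threshold $s(E)/2$, however, reaches the value $\mu/2$ found there only as
$|E|\to\infty$.

The mechanism is the following. Equation~(\ref{eq:s}) says that a column of the resolvent has about
$x^{-s}$ entries larger than $x$. This count reaches $N$ at $x=N^{-1/s}$, which is therefore the size of a
typical entry and of a typical eigenvector component. Now add a site to the matrix, with row $h$. It
couples to an existing eigenvector $u$ with strength $b=h\cdot u$, again of order $N^{-1/s}$. The new level
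can be placed next to the old one without disturbing it if $|b|\ll\omega$, and it cannot come within
$\omega$ of it if $|b|\gg\omega$.

The Supplemental Material turns this picture into a proof. The difficulty is that the relevant paths cover
the whole sample, where the tree approximation is not available, and that LMs have no on-site disorder of
order one. We bound the resolvent from above with fractional moments~\cite{AM,AW}, controlling the loops
just above the scale $1/N$ and then passing to real energies. We bound it from below by counting paths
under a tilted measure. Averages over the large entries replace averages over on-site energies.

In conclusion, the equation that locates the mobility edge also determines, through its solution $s<1$, the
resolution at which Poisson statistics ends. Several questions remain. An avoided crossing of two levels
suggests $\mathcal C(\omega)\sim\omega N^{1/s}$ below the threshold. For $s>1/2$ this would put the smallest
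gap at $N^{-1-1/(2s)}$, between the GOE value $N^{-3/2}$~\cite{FTW} and the Poisson value. We have not proved
this, since our constant $c$ is not sharp. We also do not treat the crossover at $a=1/s$ or the full law of
the smallest gap. Finally, our proof uses the Gaussian factor in the entries, although we expect only their
tail to matter.

\onecolumngrid
\newpage
\begin{center}\Large\textbf{Supplemental Material}\end{center}
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}

We collect here the proofs of Theorems 1 and 2. After some preliminaries we bound the resolvent from above
and from below, and then transfer these bounds to the eigenvectors and to the levels.

\section{Preliminaries}

\subsection{Conventions}

All statements hold for large $N$, uniformly in $E\in I$. Positive constants $C,c$ may depend on the fixed
parameters, except that in an exponent such as $N^{C\eps}$ the constant depends only on $\mu$. An event is
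\emph{likely} if it fails with probability at most $N^{-c}$, and \emph{negligible} if its probability is at
most $\exp(-N^c)$. We write $X\prec Y$ if $X\le N^\eps Y$ is likely for every $\eps>0$. Since $I$ is
arbitrary, we may enlarge it slightly or cover it by short intervals. Every statement holds, with the same
proof, for matrices of size $N+O(\ln^2N)$ with the same entry law, and so applies to minors.

Let $G=(H-z)^{-1}$ with $z=E+i\eta$. A prime denotes the minor without site $1$. The first row is
$h=(h_{1k})_{k>1}=D\zeta$, where $D$ is the diagonal matrix of its scales $d_k$. For $k,l>1$,
\begin{equation}\label{schur}
G_{11}=\frac{-1}{z-h_{11}+h^TG'h},\qquad G_{k1}=-G_{11}(G'h)_k,\qquad
G_{kl}=G'_{kl}+\frac{G_{k1}G_{1l}}{G_{11}}.
\end{equation}
The density $P$ is even and decreasing in $|h|$. Hence
$P(h)\le C\min(N^{1/\mu},N^{-1}|h|^{-1-\mu})$, and $N|h|^{1+\mu}P(h)\to\mu/2$ as $N^{1/\mu}|h|\to\infty$.
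For $\mu<t\le1$ it follows that
\begin{equation}\label{trunc}
\Pb(\max_k|h_k|>x)\le Cx^{-\mu},\qquad \Ex[|h_k|^t;|h_k|\le x]\le\frac{Cx^{t-\mu}}N,\qquad
\sum_k|h_k|^ty_k\prec\frac1N\sum_ky_k ,
\end{equation}
for any $y_k\ge0$ independent of $h$. The same bounds hold for the $d_k$.

We use two known results on the limiting resolvent.
\begin{enumerate}
\item For $\eta>0$, $G_{11}(z)$ converges in law to a variable $R(z)$ distributed as
$-1/(z+\sum_k\xi_k^2R_k(z))$~\cite{BCC}. The $\xi_k$ form a Poisson process of intensity
$\mu x^{-1-\mu}\de x$ on $(0,\infty)$, and the $R_k$ are independent copies of $R$.
\item For $|E|>E^\star$ one has $\Lambda_E(1)<1$, and $R(E+i\eta)$ converges in law as $\eta\to0$ to a real
variable $R_E=-1/(E+S_E)$~\cite{ABL}. Here $S_E$ is distributed as $\sum_k\xi_k^2R_{E,k}$. It is stable of
index $\mu/2$, with parameters continuous in $E$~\cite{BDG,ABL}.
\end{enumerate}
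We call $\pi_E$ the law of $R_E$. If $R_E$ had a fixed sign, $S_E$ would be unbounded with that sign, which
contradicts $R_E=-1/(E+S_E)$. So both signs occur, and $S_E$ has a positive density on the whole line.
Also, $\Re\sum_k\xi_k^2R_k(z)$ is stable, with a scale that stays away from zero as $\eta\to0$. Its density
is therefore bounded, and $\Ex|R(E+i\eta)|^p$ stays bounded for $0<p<1$.

\subsection{The transfer matrix and the exponent $s(E)$}

For $\mu<t<2-\mu$ put $t_\pm=(t\pm\mu)/2$. Define a $2\times2$ matrix indexed by signs,
\begin{equation}\label{M}
M_{\sigma\sigma'}(t)=\frac\mu2\int_0^\infty w^{t_--1}\,\Ex\big[|g|^{t_+};\ \sgn g=\sigma'\big]\de w,
\qquad g=\frac{-1}{E+S_E+\sigma w}.
\end{equation}
At fixed $S_E$ these are Beta integrals. With $m_\pm=\Ex[|R_E|^\mu;\pm R_E>0]$ they give
\[
M_{\pm\pm}=\frac{K_t\,m_\pm}{\Gamma(1-\mu)},\qquad
M_{\pm\mp}=\frac{K_t}{\Gamma(1-\mu)}\,\frac{m_\pm\sin\pi t_-+m_\mp\sin\pi t_+}{\sin\pi\mu}.
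\]
Since $\ell=\pi^{-1}\Gamma(\mu)(m_-e^{i\pi\mu/2}+m_+e^{-i\pi\mu/2})$, the characteristic equation of $M$ is
Eq.~(\ref{eq:Lambda}). Thus $\Lambda_E(t)$ is the Perron root of $M(t)$.

The entries are log-convex in $t$, hence so is $\Lambda_E$~\cite{kingman}. It is also analytic, symmetric
under $t\to2-t$, and divergent as $t\to\mu$. So it decreases strictly on $(\mu,1]$. This gives the
existence, uniqueness and continuity of $s(E)$, and its limit at $E^\star$. Finally, the fixed point
equation keeps the scale of $S_E$ bounded, so $m_\pm\to0$ and $s(E)\to\mu$ as $|E|\to\infty$.

\subsection{Quadratic forms in a random row}

Fix $t\in(\mu,1)$. Let $W$ be the transport distance with cost $\min(|x-y|,|x-y|^{t/2})$. For a complex
symmetric matrix $B$, let $\pi_B$ be the empirical law of its diagonal entries. We call $B$
\emph{$\delta$-regular} at $E$ if
\[
W(\pi_B,\pi_E)+N^{-2}\sum_{k\ne l}|B_{kl}|^t\le\delta .
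\]

\stmt{Lemma 1} Let $B$ be $\delta$-regular and independent of $h$.

(a) As $\delta\to0$ and $N\to\infty$, the law of $h^TBh$ approaches that of $S_E$.

(b) There is $\delta_0>0$ such that, for $\delta\le\delta_0$, the sixth largest singular value $\chi$ of
$D(\Re B)D$ satisfies $\Ex\chi^{-2}\le C$.

(c) Given $D$, the sum of $\Re\,h^TBh$ and any real affine function of $h$ has a density bounded by
$C/\chi$. This remains true after adding a real symmetric rank one matrix to $B$ and conditioning on one
linear form in $h$.

(d) For real $B$, the convergence in (a) is uniform convergence of densities. It persists if one adds
$-h_{11}$ and a rank one form that tends to zero in probability.

\pf (a) On the event $\max|h_k|\le x$, Eq.~(\ref{trunc}) bounds the $t$-th moment of the off-diagonal part by
$Cx^{2(t-\mu)}\delta$. This part therefore tends to zero in probability. The diagonal part is a sum of
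independent terms, and $\pi_B$ approaches $\pi_E$ with bounded moments of order $t/2>\mu/2$. The generalized
central limit theorem gives the limit $\sum_k\xi_k^2R_{E,k}$.

(b) Choose $c_0$ with $\pi_E(|x|\ge2c_0)\ge3/4$. For small $\delta$, at least $2N/5$ indices $l$ have
$|\Re B_{ll}|\ge c_0$ and at most $N/200$ off-diagonal entries $|B_{lm}|>c_0/10$. Split them into six groups
of size at least $N/16$. In each group in turn, select the index with the largest scale among those $m$ with
$|B_{lm}|\le c_0/10$ for all previously selected $l$. There are at least $N/30$ candidates each time. The
selected $6\times6$ block of $\Re B$ is diagonally dominant, so $\chi\ge(c_0/2)\min d_l^2$, the minimum being
over the selected indices. The largest of $N/30$ independent scales has bounded negative moments of every
order. This follows from the tail assumption and from $\Pb(N^{1/\mu}d\le x)\le Cx$.

(c) Given $D$, we have a quadratic polynomial in Gaussian variables. The rank one term removes at most one
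singular value larger than or equal to $\chi$ from its quadratic part, and the restriction to a hyperplane
at most two. Three remain, so the characteristic function is bounded by $(1+4\xi^2\chi^2)^{-3/4}$. The
integral of this bound is $C/\chi$.

(d) By (b), the average of the same bound over $D$ is at most $C(1+|\xi|)^{-3/2}$. Use Fourier inversion and
dominated convergence. \hfill$\square$

\subsection{Wegner and Minami estimates}

Fix a small $\tau>0$ and set $w^n_{ij}=|h_{ij}\psi_n(i)\psi_n(j)|\,\one(|h_{ij}|>N^{-\tau})$.

\stmt{Lemma 2} If $F\ge0$ is a random function of the energy that is independent of $h_{ij}$, then
\begin{equation}\label{area}
\Ex\sum_nw^n_{ij}F(\lambda_n)\le CN^{\mu\tau-1}\int\Ex F(E)\,\de E .
\end{equation}
Outside a negligible event, for all $n$ and all sets $V$ of sites,
\begin{equation}\label{virial}
|\lambda_n|\sum_{i\in V}\psi_n(i)^2\le\sum_{i\in V}\sum_jw^n_{ij}+CN^{-(1-\mu)\tau}.
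\end{equation}

\pf Vary $x=h_{ij}$ with all other entries fixed. Along an eigenvalue branch,
$|\de\lambda_n/\de x|\ge|\psi_n(i)\psi_n(j)|$. The determinant of $H-E$ has degree at most two in $x$, so
almost every $E$ is crossed at most twice. Since $|x|P(x)\le CN^{\mu\tau-1}$ for $|x|>N^{-\tau}$, a change of
variables gives Eq.~(\ref{area}).

Next, $\lambda_n\psi_n(i)^2=\sum_jh_{ij}\psi_n(i)\psi_n(j)$. The total contribution of the entries below
$N^{-\tau}$ is bounded by the largest row sum of their moduli. Such a row sum has mean at most
$CN^{-(1-\mu)\tau}$, and Chernoff's bound gives Eq.~(\ref{virial}). \hfill$\square$

\smallskip
Energies in $I$ stay away from zero. Taking all sites in Eq.~(\ref{virial}) therefore gives
$\sum_{ij}w^n_{ij}\ge c$ for $\lambda_n\in I$. For intervals $J\subset I$, any $\eps>0$, and $|J|,x$ bounded
below by a fixed power of $N$, we obtain
\begin{equation}\label{wegner}
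\Ex\,\#\{\lambda_n\in J\}\le N^{1+\eps}|J|,\qquad
\Ex\,\#\{n\ne m:\lambda_n\in J,\ |\lambda_n-\lambda_m|\le x\}\le N^{2+\eps}|J|x .
\end{equation}
For the first bound take $F=\one_J$ and $\tau$ small. For the second, multiply $F$ by the number of
eigenvalues within $x$ of $E$ of the minor $H^{(i)}$ without site $i$. By interlacing, this number bounds
the number of partners $m$. This use of interlacing is borrowed from Ref.~\cite{CGK}.

Lemma 2 also lets us discard rare minors. If an event $\mathcal B(H',E)$ has probability at most $N^{-c}$
for each $E\in I$, then, choosing $\tau$ small compared with $c$,
\begin{equation}\label{discard}
\Ex\sum_{\lambda_n\in I}\sum_i\psi_n(i)^2\,\one[\mathcal B(H^{(i)},\lambda_n)]\le N^{1-c'}.
\end{equation}

\section{Upper bound on the resolvent}

In this section $\max_Is<t<1$, so that $\Lambda_E(t)<1$ on $I$. We set $Y_k=\sum_l|G_{kl}|^t$. The Ward
identity $\sum_l|G_{kl}|^2=\Im G_{kk}/\eta$ and Eq.~(\ref{schur}) give
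\begin{equation}\label{ward}
\frac{Y_k}N\le C\left(\frac{|G_{kk}|}{N\eta}\right)^{t/2},\qquad
\sum_{k>1}|G_{kk}-G'_{kk}|\le\frac1\eta,\qquad W(\pi_G,\pi_{G'})\le\frac C{N\eta}.
\end{equation}
In particular, for $N\eta\gg1$ a resolvent is regular as soon as $W(\pi_G,\pi_E)$ is small.

\subsection{One cavity step}

Let $(f_+,f_-)$ be the right Perron vector of $M(t)$, normalized by $f_++f_-=1$. On the closed upper half
plane without the origin define
\[
f(g)=|g|^{-t_-}f_+^{\,1-\phi/\pi}f_-^{\,\phi/\pi},\qquad\phi=\arg g .
\]

\stmt{Lemma 3} There are $\delta_1>0$ and $\Lambda'<1$ with the following property. Suppose that
$|z-E|\le\delta_1$, $N\Im z\ge1/\delta_1$ and $W(\pi_{G'},\pi_E)\le\delta_1$. Let $\Ex'$ be the average over
the first row and $h_{11}$. Then for all $k$ and $t_-<p<1$,
\[
N\Ex'\big[|h_k|^t|G_{11}|^tf(G_{11})\big]\le\Lambda'f(G'_{kk}),\qquad
N\Ex'\big[|h_k|^t|G_{11}|^p\big]\le C_pf(G'_{kk}),\qquad \Ex'|G_{11}|^p\le C_p .
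\]

\pf The last bound follows from Lemma 1(b,c). For the others write $G'_{kk}=|g|e^{i\phi}$ and
$h_k=y|g|^{-1/2}$. Then $NP(h_k)|h_k|^t\de h_k\le C|g|^{-t_-}|y|^{2t_--1}\de y$, and
\[
-1/G_{11}=Q(y)=e^{i\phi}y^2+2yb+Q_0=e^{i\phi}(y+e^{-i\phi}b)^2+Q_1,\qquad
b=|g|^{-1/2}\sum_{l\ne k}G'_{kl}h_l .
\]
Both $Q_0$ and $Q_1$ equal $z-h_{11}$ plus a quadratic form in $(h_l)_{l\ne k}$. For $Q_0$ its matrix is a
submatrix of $G'$, and for $Q_1$ it is the resolvent with sites $1$ and $k$ removed. Both are regular by
Eq.~(\ref{ward}). Lemma 1 thus bounds $\Ex'|Q(y)|^{-p'}$ and $\Ex'|Q_1|^{-p'}$ for every $0<p'<1$, uniformly
in $y$. This gives uniform integrability for bounded $y$.

For large $y$, choose $p'\in(\max(p,1/2),1)$ with $p/p'>2t_-$, which is possible because $p>t_-$ and
$2t_-<1$. The complex roots of $Q$ are at distance $2|Q_1|^{1/2}$, so
$\int|Q(y)|^{-p'}\de y\le C|Q_1|^{1/2-p'}$. H\"older's inequality yields
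\[
\Ex'\int_{|y|>A}|y|^{2t_--1}|Q(y)|^{-p}\de y\le CA^{2t_--p/p'},
\]
which vanishes as $A\to\infty$. The second bound follows.

For the first bound it suffices to consider sequences with $\delta_1\to0$ along which $E$ and $\phi$ converge.
Then $b\to0$ in probability by Eqs.~(\ref{trunc}) and (\ref{ward}), and $Q_0\to E+S_E$ in law by Lemma 1(a).
Since $|g|\le N$, we have $N^{1/\mu}|h_k|\to\infty$ at fixed $y\ne0$, and $P$ may be replaced by its tail.
By the estimates above with $p=t_+$, the left side divided by $|g|^{-t_-}$ converges to
\[
\mathcal K(\phi)=\frac\mu2\int_0^\infty w^{t_--1}\,\Ex\big[|\hat g|^tf(\hat g)\big]\de w,\qquad
\hat g=\frac{-1}{E+S_E+we^{i\phi}} .
\]
By Eq.~(\ref{M}), $\mathcal K(0)=\Lambda_E(t)f_+$ and $\mathcal K(\pi)=\Lambda_E(t)f_-$. The function
$\mathcal K$ is continuous on $[0,\pi]$ by dominated convergence, since
$|X+we^{i\phi}|\ge\big||X|-w\big|$ for real $X$.

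Now $|\hat g|^tf(\hat g)$ is a constant times the modulus of a complex power of $\hat g$. At fixed $S_E$ the
integral is therefore the $L^1$ norm, on the line $\Im\xi=\phi$, of a function analytic in
$\xi=\ln w+i\phi$. By the three lines theorem it is log-convex in $\phi$, and so is its average
$\mathcal K$. Since $\ln f(e^{i\phi})$ is linear in $\phi$, we conclude that
$\mathcal K(\phi)\le\Lambda_E(t)f(e^{i\phi})$. \hfill$\square$

\subsection{Energies above the real axis}

\stmt{Proposition 1} Fix $\delta>0$, $0<\kappa<1/2$, and $0<r\le t/2$ with $t+r<1$. Let $z=E+i\eta$ with
$\eta=N^{-1+\kappa}$. There is a likely event $\Omega$ on which
$N^{-1}\sum_k(\Im G_{kk}(z))^{t/2}\le\eta^{t/4}$ and $G(z')$ is $\delta$-regular at $E$ for all
$|z'-z|\le\eta/2$. For such $z'$,
\begin{equation}\label{moment}
\Ex\Big[\one_\Omega\sum_k\big(1+|G_{kk}(z')|^r\big)Y_k(z')\Big]\le CN .
\end{equation}

\pf We first prove Eq.~(\ref{moment}) with $\Omega$ replaced by $\{W(\pi_{G(z')},\pi_E)\le\delta_1/2\}$, for
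any $z'$ with $|z'-E|\le\delta_1$ and $\Im z'\ge\eta/2$. Equation~(\ref{schur}) gives
\begin{equation}\label{Yrec}
Y_1\le|G_{11}|^t\Big(1+\sum_k|h_k|^tY'_k\Big).
\end{equation}
For the minor with $j$ sites removed, let $\mathcal G_j$ be the event $W\le\delta_1/2+Cj/(N\Im z')$. Let
$U_j$ be the mean of $\one_{\mathcal G_j}f(G_{kk})Y_k$ in that minor, which does not depend on $k$. By
Eq.~(\ref{ward}), $\mathcal G_j\subset\mathcal G_{j+1}$. Lemma 3 and Eq.~(\ref{Yrec}) then give
$U_j\le C+\Lambda'U_{j+1}$ for $j\le\ln^2N$. Since $U_j\le CN^2$ by Eq.~(\ref{ward}), iteration gives
$U_1\le C$. One more use of Eq.~(\ref{Yrec}), with $p=t$ and $p=t+r$ in Lemma 3, proves the claim.

It remains to show that $W$ is small. Let $W_y$ be its value at $E+iy$, and assume $\delta\le\delta_1/2$.
The Ward identity gives $(\Im G_{kk})^{t/2}\le y^{t/2}Y_k$. By the claim and Markov's inequality, except with
probability $Cy^{t/4}$, either $W_y>\delta_1/2$ or $N^{-1}\sum_k(\Im G_{kk})^{t/2}\le y^{t/4}$.
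By the spectral theorem,
\[
|G_{kk}(z')-G_{kk}(E+iy)|\le\Im G_{kk}(E+iy)\qquad\text{for }|z'-E-iy|\le y/2 .
\]
In the second case $W$ therefore changes by at most $Cy^{t/4}$ on this disc. We now halve $y$ repeatedly and
sum the errors and probabilities. If $W_{y_0}\le\delta/4$ for a small $y_0$, then $W$ grows by at most
$Cy_0^{t/4}$ all the way down to $\eta$, including the last disc, except with probability $Cy_0^{t/4}$.

We use this twice. As in Refs.~\cite{BCC,BG}, we also use concentration: changing one row changes $\pi_G$ by
at most $C/(Ny)$ in the distance $W$. By Azuma's inequality, $W_y$ and the averages of Lipschitz functions
under $\pi_G$ have Gaussian tails on the scale $1/(\sqrt Ny)$.

First take for $y_0$ a small constant. The two known results quoted above make $W_{y_0}$ arbitrarily small
with probability tending to one. By continuity and compactness, finitely many values of $y_0$ cover all
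$E\in I$. Descending to $y=N^{-1/4}$ gives $W_y\le\delta/8$ with probability at least $1/2$. Concentration
improves this to $W_y\le\delta/4$ outside a negligible event. The second descent starts from $y_0=N^{-1/4}$
and fails with probability at most $CN^{-t/16}$. \hfill$\square$

\subsection{Real energies}

\stmt{Proposition 2} (a) $\sum_{kl}|G_{kl}(E)|^t\prec N$.

(b) For every $\eps>0$, the mean number of $\lambda_n\in I$ with $\|\psi_n\|_t^t>N^\eps$ is at most
$N^{1-c}$. Here $\|v\|_t^t=\sum_k|v_k|^t$.

(c) Fix $\delta>0$ and $0<\kappa<1/10$, and let $\eta=N^{-1+\kappa}$. It is likely that the following holds
for all $|E'-E|\le\eta$. Let $B=\sum_{n\in\mathcal S}\psi_n\psi_n^T/(\lambda_n-E')$, where $\mathcal S$ omits
only eigenvalues within $\eta$ of $E'$ and contains none within $N^{-1-\kappa}/2$ of $E'$. Then $B$ is
$\delta$-regular at $E'$ and $N^{-1}\sum_k\|Be_k\|_2^t\le N^{3\kappa}$. By Eq.~(\ref{wegner}), these
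conclusions are likely for $G(E)$ itself.

\pf For $\gamma\ge0$ consider two statements.
\begin{itemize}
\item[$(A_\gamma)$] For every $\eps>0$ there is $\kappa>0$ such that it is likely that
$\|\psi_n\|_t^t\le N^{\gamma+\eps}$ whenever $|\lambda_n-E|\le N^{-1+\kappa}$.
\item[$(B_\gamma)$] $\sum_{kl}|G_{kl}(E)|^t\prec N^{1+\gamma}$.
\end{itemize}

\emph{Step 1: $(A_\gamma)$ holds for $\gamma=1-t-r$.} If $|\lambda_n-E|\le\eta=N^{-1+\kappa}$, then
$\psi_n=(\lambda_n-z)G(z)\psi_n$ and $\psi_n(l)^2\le2\eta|G_{ll}(z)|$. Since
$|\psi_n(l)|^t\le|\psi_n(l)|^{2r}$, Eq.~(\ref{moment}) gives
\[
\|\psi_n\|_t^t\le C\eta^{t+r}\sum_l|G_{ll}(z)|^rY_l(z)\prec N^{1-t-r+\kappa}.
\]

\emph{Step 2: $(A_\gamma)$ implies $(B_{\gamma'})$ with $\gamma'=\max(0,2\gamma+t-1)$.} Take $\kappa\le\eps$
from $(A_\gamma)$, $\eta=N^{-1+\kappa/2}$, and an integer $m\ge20/(\kappa t)$. Then
\[
G(E)=\sum_{j<m}(-i\eta)^jG(z)^{j+1}
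+\sum_n\left(\frac{-i\eta}{\lambda_n-z}\right)^m\frac{\psi_n\psi_n^T}{\lambda_n-E}.
\]
By Cauchy's estimates and subharmonicity, $|\eta^j(G^{j+1})_{kl}|^t$ is at most $C_j$ times the average of
$|G_{kl}(z')|^t$ over $|z'-z|\le\eta/2$. By Eq.~(\ref{moment}), the first sum contributes $\prec N$ to
$\sum_{kl}|G_{kl}(E)|^t$. In the second sum, eigenvalues farther than $N^{-1+\kappa}$ from $E$ contribute at
most $1$. By Eq.~(\ref{wegner}), it is likely that at most $N^{2\eps}$ others remain and that none is within
$N^{-1-\eps}$ of $E$. They contribute at most
$\sum_n|\lambda_n-E|^{-t}\|\psi_n\|_t^{2t}\le N^{t+2\gamma+5\eps}$.

\emph{Step 3: $(B_\gamma)$ implies $(A_\gamma)$.} Remove sites $i$ and $j$. Call $G^{(ij)}$ the remaining
resolvent and $h_i,h_j$ the two rows restricted to the remaining sites. On those sites
$\psi_n=-G^{(ij)}(\lambda_n)[\psi_n(i)h_i+\psi_n(j)h_j]$, with a single term if $i=j$. Hence
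$\|\psi_n\|_t^t\le\Phi_{ij}(\lambda_n)$, where
\[
\Phi_{ij}(E)=2+\|G^{(ij)}(E)h_i\|_t^t+\|G^{(ij)}(E)h_j\|_t^t .
\]
This function does not depend on $h_{ij}$, and $\Phi_{ij}(E)\prec N^\gamma$ by $(B_\gamma)$ and
Eq.~(\ref{trunc}). Apply Lemma 2 to the indicator of $\Phi_{ij}>N^{\gamma+\eps}$ on an interval $J$. For
small $\tau$, the mean number of $\lambda_n\in J$ with $\|\psi_n\|_t^t>N^{\gamma+\eps}$ is at most
$N^{1-c}|J|$. Taking $|J|=2N^{-1+c/2}$ gives $(A_\gamma)$.

Each round of Steps 2 and 3 doubles $1-t-\gamma$, until $\gamma=0$. This proves (a). Step 3 with $J=I$ then
proves (b).

For (c), let $z=E+i\eta$. The coefficients of $\psi_n\psi_n^T$ in $B$ and in $G(z)$ differ by at most
$CN^{2\kappa}\eta/|\lambda_n-z|^2$. Therefore
\[
|B_{kl}-G_{kl}(z)|\le CN^{2\kappa}\big(\Im G_{kk}(z)\,\Im G_{ll}(z)\big)^{1/2},\qquad
\|Be_k\|_2^t\le CN^{2\kappa t}Y_k(z).
\]
Proposition 1 gives both conclusions, because $N^{\kappa t}\eta^{t/4}\to0$. \hfill$\square$

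\section{Lower bound on the resolvent}

\stmt{Proposition 3} For every $\eps>0$, it is likely that at least $N^{2-\eps}$ entries of $G(E)$ exceed
$N^{-1/s(E)-\eps}$ in modulus.

\smallskip
Fix $E_0\in I$ and a small $\eps$, and put $s=s(E_0)$. By compactness it suffices to show, for $E$ near $E_0$,
that it is likely that $N^{2-C\eps}$ entries exceed $N^{-1/s}$. We attach a path of new sites to the matrix
and count how often it produces a large entry. The change of measure is the usual exponential tilt for
branching random walks. Related counts of resonant paths on trees appear in Refs.~\cite{AW,ABL}.

\subsection{A tilted chain}

Restrict Eq.~(\ref{M}) at $E_0$ to $w,|g|\in[1/A,A]$. The Perron root $\Lambda^A(t)$ of the restricted matrix
is smooth and log-convex in $t$, and increases to $\Lambda_{E_0}(t)$ as $A\to\infty$. For large $A$ there is
thus $t_*\in(s-\eps,s]$ with $\Lambda^A(t_*)=1$. Since $\Lambda^A(1)<1$, the logarithmic derivative at $t_*$
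is a negative number $-\nu$. Let $f^A_\pm$ be the right Perron vector at $t_*$, and let $\varrho$ be the
density of $E_0+S_{E_0}$.

We define a Markov chain, starting from $X_0$ uniform on $[-2,-1]$ and $g_0=-1/X_0$. Given
$\sigma=\sgn g_{j-1}$, the pair $(X_j,w_j)$ has, on the restricted set, the density
\begin{equation}\label{tilt}
\frac\mu2\,w^{-1-\mu/2}|g|^{\mu/2}y^{t_*}\varrho(X)\,\frac{f^A_{\sgn g}}{f^A_\sigma},\qquad
g=\frac{-1}{X+\sigma w},\quad y=(w|g|)^{1/2}.
\end{equation}
We call $g_j,y_j$ the corresponding values. The stationary mean of $\ln y_j$ is $-\nu$. Take
$L=\lfloor(1/s-15\eps)\nu^{-1}\ln N\rfloor$. By the law of large numbers, with probability tending to one,
\begin{equation}\label{tube}
\Big|\sum_{j=1}^n\ln y_j+\nu n\Big|\le\eps\ln N\qquad\text{for all }n\le L .
\end{equation}

\subsection{Attaching a path}

Call the given matrix $H^\circ$ and its resolvent at $E$ $G^\circ$. Add sites $0,\dots,L$, with rows $h_j$
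towards the old sites, and set
\[
X_j=E-h_{jj}+h_j^TG^\circ h_j,\qquad J_j=h_{j-1,j},\qquad w_j=J_j^2|g_{j-1}|,\qquad
g_j=\frac{-1}{X_j+J_j^2g_{j-1}},
\]
with $g_0=-1/X_0$. Let $\theta=N^{-1/s+\eps}$, and choose $t\in(s,1)$ with $1/t>1/s-\eps/2$. We keep $E$ so
close to $E_0$ that $s(E)<t$. By Proposition 2(a) and Eq.~(\ref{trunc}), it is likely for $j\ne j'$ that
\begin{equation}\label{loops}
\|G^\circ h_j\|_t^t\le N^\eps,\qquad\sum_k|h_{j'k}(G^\circ h_j)_k|\le\theta/A .
\end{equation}
Call $H^\circ$ \emph{typical} if $G^\circ$ is $\delta$-regular and Eq.~(\ref{loops}) has conditional
probability at least $1-N^{-c}$ given $H^\circ$. By Proposition 2(c) and Markov's inequality, this is likely
for small $c$.

Fix a typical $H^\circ$. The $X_j$ are then independent. By Lemma 1(d), for small $\delta$ and $E$ close to
$E_0$, their density is at least $e^{-\eps\nu}\varrho$ on the compact set used by the chain. Given the
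previous variables and $X_j$, the density of $w_j$ on that set is at least
$e^{-\eps\nu}(\mu/2N)|g_{j-1}|^{\mu/2}w^{-1-\mu/2}$.

Let $\mathcal A$ be the event that all of the following hold:
\begin{itemize}
\item the $(X_j,w_j)$ lie in the support of the chain and satisfy Eq.~(\ref{tube});
\item Eq.~(\ref{loops}) holds for all $j\ne j'$;
\item $|h_{jj'}|\le\theta$ for all new sites with $|j-j'|\ge2$.
\end{itemize}
Define a measure $\mathbb Q$ by drawing $(X_j,w_j)$ from the chain, giving the $J_j$ fair signs, and drawing
each $(h_j,h_{jj})$ from its conditional law given $X_j$. The other entries keep their laws. Under $\mathbb Q$,
any two $X_j$ have a bounded joint density on a compact set, where their original density is bounded below.
An event involving two rows is therefore at most $C$ times more probable than before. Also
$\Pb(|h_{jj'}|>\theta)\le CN^{-1+\mu/s}$. A union bound over the $O(\ln^2N)$ pairs gives
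$\mathbb Q(\mathcal A)\ge1/2$.

In the ratio of the original density to Eq.~(\ref{tilt}), the factors $|g_j|^{\mu/2}$ and $f^A$ telescope.
Using Eq.~(\ref{tube}), we find
\begin{equation}\label{PA}
\Pb(\mathcal A\,|\,H^\circ)\ge c\,N^{-L}e^{-2\eps\nu L}e^{t_*(\nu L-\eps\ln N)}\ge N^{-L+1-C_1\eps},
\end{equation}
where $C_1$ depends only on $\mu$.

\subsection{Counting the paths}

Let $G^{[n]}$ be the resolvent at $E$ of the matrix on the old sites and the sites $0,\dots,n$. Its block on
the new sites is the inverse of a Schur complement. On $\mathcal A$, this complement differs entrywise by at
most $2\theta$ from the tridiagonal matrix $T_n$ with diagonal $-X_j$ and off-diagonal $J_j$. The last column
$x_n$ of $T_n^{-1}$ satisfies
\[
|x_n(j)|=|g_jg_n|^{1/2}\prod_{i=j+1}^ny_i,\qquad T_n^{-1}=\sum_{j\le n}\frac{x_jx_j^T}{g_j}.
\]
Equation~(\ref{tube}) gives $\|T_n^{-1}\|\le N^{5\eps}$ and $|x_n(0)|\ge N^{-1/s+14\eps}/A$. The block of
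$G^{[n]}$ therefore differs from $T_n^{-1}$ by at most $N^{-1/s+12\eps}$ in norm, and
\[
|G^{[n]}_{n0}|\ge\Theta:=N^{-1/s+13\eps}\qquad\text{for all }n\le L .
\]
On the other hand, let $k$ be an old site with $|h_{n+1,k}|\ge1/A$. Then Eq.~(\ref{loops}) gives
\[
|G^{[n]}_{k0}|=\Big|\sum_{j\le n}(G^\circ h_j)_kG^{[n]}_{j0}\Big|\le2(L+1)\theta N^{5\eps}<\Theta .
\]
Since $|J_{n+1}|\ge1/A$, site $n$ is the only remaining site $k$ with both $|h_{n+1,k}|\ge1/A$ and
$|G^{[n]}_{k0}|\ge\Theta$. Starting from $L$ and removing sites one at a time, we can thus \emph{recover the
whole path from its two ends} and the enlarged matrix.

Let $\eps'=(C_1+1)\eps$. Let $\mathcal E$ be the event that $H^\circ$ is typical and at most $N^{2-\eps'}$
entries of $G^\circ$ reach $\Theta/2$. On the old sites,
\[
G^{[L]}-G^\circ=\sum_{j,j'}(G^\circ h_j)\,G^{[L]}_{jj'}\,(G^\circ h_{j'})^T .
\]
On $\mathcal A$, the $t$-th powers of the entries of this matrix sum to at most $N^{8\eps}$, so at most
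$N^{1+9\eps}$ of them reach $\Theta/2$. Hence on $\mathcal E\cap\mathcal A$ at most $2N^{2-\eps'}$ entries of
$G^{[L]}$ reach $\Theta$.

Now let every ordered $(L+1)$-tuple of sites of the enlarged matrix play the role of the path. There are at
least $N^{L+1}/2$ tuples, and by symmetry each has the same probability of $\mathcal E\cap\mathcal A$. A tuple
for which this event occurs is determined by its ends, and its ends give an entry that reaches $\Theta$.
At most $2N^{2-\eps'}$ tuples can therefore occur together. Taking expectations and using Eq.~(\ref{PA}),
\[
\tfrac12N^{2-C_1\eps}\,\Pb(\mathcal E)\le2N^{2-\eps'} .
\]
So $\Pb(\mathcal E)\le4N^{-\eps}$, which proves Proposition 3. \hfill$\square$

\section{Eigenvector statistics}

\subsection{Conditioning on an eigenvalue}

Fix the minor $H'$. Almost surely, $E$ is an eigenvalue of $H$ exactly when $h_{11}=E+h^TG'(E)h$. The
eigenvector is then $\psi(1)(1,-G'h)$, and the derivative of the right side in $E$ is $\psi(1)^{-2}$.
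Changing variables from $h_{11}$ to $E$ gives, for any test function $\Phi\ge0$,
\begin{equation}\label{palm}
\Ex'\sum_n\psi_n(1)^2\,\Phi(\lambda_n,H)=\int\de E\int\Phi(E,H)\,\de\Pm_E,\qquad
\Pm_E(\mathcal B)=\Ex'\big[P(E+h^TG'(E)h);\mathcal B\big].
\end{equation}
Under the measure $\Pm_E$, the entry $h_{11}$ is set so that $E$ is an eigenvalue. The total mass of $\Pm_E$
is the density at the origin of $E-h_{11}+h^TG'h$.

Since $\sum_i\psi_n(i)^2=1$, multiplying Eq.~(\ref{palm}) by $N$ and averaging over $H'$ counts each
eigenvalue once. In particular, Lemma 1(d), Proposition 2(c) and Eq.~(\ref{discard}) confirm that
$N^{-1}\Ex\sum_{\lambda_n\in I}\varphi(\lambda_n)\to\int_I\varphi\rho$ for continuous $\varphi$.

Suppose that $G'(E)$ is a $\delta_0$-regular real matrix plus a term of rank at most one. Then:
\begin{enumerate}
\item[(P1)] If $\mathcal B$ depends only on $D$, then $\Pm_E(\mathcal B)\le C\,\Pb(\mathcal B)^{1/2}$.
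Negligible events for $h$ remain negligible under $\Pm_E$.
\item[(P2)] For a fixed vector $v\ne0$, $\Pm_E(|h\cdot v|\le x\|Dv\|_2)\le Cx$.
\item[(P3)] If a fixed matrix $B$ has $N^{-1}\sum_k\|Be_k\|_2^t\le x^t$, then $\|Bh\|_2\le N^\eps x$ outside a
set of $\Pm_E$-measure $N^{-c}$.
\end{enumerate}
The first claim in (P1) follows from Lemma 1(b,c) and the Cauchy--Schwarz inequality, and the second from
$P\le CN^{1/\mu}$. For (P2), condition on $D$ and on the Gaussian variable $h\cdot v$, and use Lemma 1(b,c).
For (P3), the components of $Bh$ are Gaussian given $D$, so $\|Bh\|_2\le N^{\eps/2}\|BD\|_{\rm HS}$ outside a
negligible event. Moreover $\|BD\|_{\rm HS}^t\le\sum_kd_k^t\|Be_k\|_2^t\prec x^t$, and (P1) applies.

We also use an elementary fact. If $N^{1-\eps}/3$ components of a fixed vector $v$ exceed $x$ in modulus, then
outside a negligible event one of them meets a scale $d_k\ge N^{-2\eps/\mu}$. Hence
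\begin{equation}\label{hit}
\|Dv\|_2\ge xN^{-2\eps/\mu}.
\end{equation}

\subsection{Proof of Theorem 2}

Equation~(\ref{eq:up}) is Proposition 2(b), applied on short intervals with $t$ slightly above $s$.

For Eq.~(\ref{eq:low}), consider minors for which $G'(E)$ is $\delta_0$-regular, satisfies
$N^{-1}\sum_k\|G'e_k\|_2^t\le N^\eps$, and has $N^{2-\eps}$ entries above $x=N^{-1/s(E)-\eps}$. These
properties are likely by Propositions 2(c) and 3, so Eq.~(\ref{discard}) disposes of all other minors.

At least $N^{1-\eps}/3$ rows $k$ of $G'$ contain $N^{1-\eps}/3$ entries above $x$. For each of them,
Eq.~(\ref{hit}), (P1) and (P2) give
\[
\Pm_E\big(|(G'h)_k|<xN^{-2\eps/\mu-\eps}\big)\le CN^{-\eps}.
\]
By Markov's inequality, outside a set of measure $CN^{-\eps}$ this happens for fewer than half of these rows.
By (P3), also $|\psi(1)|\ge N^{-C\eps}$ outside a set of measure $N^{-c}$. Then $N^{1-\eps}/6$ components of
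$\psi$ exceed $N^{-1/s(E)-C\eps}$. We integrate over $E$ with Eq.~(\ref{palm}) and rename $\eps$.
\hfill$\square$

\section{Level statistics}

\subsection{Reduction to one level of the minor}

We now prove Theorem 1. The passage through the eigenvalues of a minor follows the approach to level
repulsion of Ref.~\cite{ESY}. Fix small $\eps,\delta>0$ and $0<\kappa<\min(1/10,(a-1)/2)$. For an eigenvalue
$\lambda_u$ of $H'$ with eigenvector $u$, write
\[
G'(E)=B(E)+\frac{uu^T}{\lambda_u-E},\qquad b=h\cdot u .
\]
Call $\lambda_u$ \emph{good} if it has three properties:
\begin{enumerate}
\item no other eigenvalue of $H'$ lies within $N^{-1-\kappa}$ of it;
\item $B(E)$ satisfies the conclusions of Proposition 2(c) for all $|E-\lambda_u|\le\omega$;
\item $u$ satisfies Eqs.~(\ref{eq:up}) and (\ref{eq:low}).
\end{enumerate}
The mean number of eigenvalues near $I$ that are not good is at most $N^{1-c}$. For the first property use
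Eq.~(\ref{wegner}), and for the third use Theorem 2. For the second, cut the energy axis into cells of length
$N^{-1+\kappa}$. Proposition 2(c) fails in a cell with probability at most $N^{-c}$. By Eq.~(\ref{wegner}),
the number of eigenvalues in a cell has second moment at most $N^{2\kappa+o(1)}$. The Cauchy--Schwarz
inequality gives the claim.

Let $k_n$ be the number of other eigenvalues of $H$ within $\omega$ of $\lambda_n$, so that
$\mathcal N=\sum_{\lambda_n\in I}\sum_ik_n\psi_n(i)^2$. By interlacing, $k_n$ is at most the number of
eigenvalues of $H^{(i)}$ within $\omega$ of $\lambda_n$. Let $V_n$ be the set of sites $i$ for which none of
these is good. Apply Eq.~(\ref{virial}) to $V_n$, and Eq.~(\ref{area}) with $F(E)$ the number of bad
eigenvalues of $H^{(i)}$ within $\omega$ of $E$. The terms with $i\in V_n$ contribute at most
\[
CN^{2-c+\mu\tau}\omega+CN^{-(1-\mu)\tau}\,\Ex\,\mathcal N
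\]
to $\Ex\,\mathcal N$, up to a negligible error. By Eq.~(\ref{wegner}), this is at most $N^{2-c'}\omega$ for
small $\tau$. In the remaining terms $k_n\le1$, because good eigenvalues are isolated. Equation~(\ref{palm})
now gives
\begin{equation}\label{pairs}
\Ex\,\mathcal N=N\,\Ex\sum_{u\ \rm good}\ \int_{I\cap[\lambda_u-\omega,\lambda_u+\omega]}\Pm_E(k=1)\,\de E
+O(N^{2-c'}\omega),
\end{equation}
where $k$ counts the other eigenvalues of $H$ within $\omega$ of $E$. Properties (P1)--(P3) apply throughout
this integral.

\subsection{The Poisson regime}

Let $a<1/s$ on $I$. Equation~(\ref{eq:up}), together with (P3) for the row vector $u^T$ and $t=s+\eps$, gives
$|b|\le N^{-1/s+C\eps}$ outside a set of $\Pm_E$-measure $N^{-c}$. For small $\eps$ this is less than
$\delta\omega$. The same bound is likely under the original law, by Eq.~(\ref{trunc}).

Extend $u$ by zero on site $1$. Then $\|(H-\lambda_u)u\|_2=|b|$, so $H$ has an eigenvalue within $|b|$ of
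$\lambda_u$. Suppose that
\[
\delta\omega<|E-\lambda_u|\le(1-\delta)\omega .
\]
If $|b|<\delta\omega$, this eigenvalue differs from $E$ and lies within $\omega$ of it, so $k=1$. In the same
range of $E$, the term $b^2/(\lambda_u-E)$ tends to zero in probability. By Lemma 1(d), the total mass of
$\Pm_E$ is then $\rho(E)$, up to an error that vanishes as $N\to\infty$ and $\delta\to0$. The other values of
$E$ contribute at most $C\delta\omega$ to the integral, by (P1).

Each integral in Eq.~(\ref{pairs}) is thus $2\omega\rho(\lambda_u)$, up to a relative error that vanishes in
the same limit. The exceptions are the $\lambda_u$ within $\omega$ of the ends of $I$, whose mean number is
$o(N)$ by Eq.~(\ref{wegner}). Summing over $u$ gives $\mathcal C(\omega)\to1$.

\subsection{The repulsive regime}

Let $a>1/s$ on $I$. If $k=1$, then by interlacing $H$ has eigenvalues $\lambda_-<\lambda_u<\lambda_+$ with
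$\lambda_+-\lambda_-\le\omega$. With $F(x)=x-h_{11}+h^TB(x)h$, they satisfy
$F(\lambda_\pm)=b^2/(\lambda_\pm-\lambda_u)$. Since $\lambda_u$ is isolated, on $[\lambda_-,\lambda_+]$ we have
\[
F'(x)=1+\|B(x)h\|_2^2\le\Xi:=1+4\|B(\lambda_u)h\|_2^2 .
\]
It follows that
\[
\frac{4b^2}\omega\le\frac{b^2}{\lambda_+-\lambda_u}+\frac{b^2}{\lambda_u-\lambda_-}
=F(\lambda_+)-F(\lambda_-)\le\omega\,\Xi .
\]
By (P3), $\Xi\le N^{C\kappa}$ outside a set of measure $N^{-c}$. By Eqs.~(\ref{eq:low}) and (\ref{hit}),
$\|Du\|_2\ge N^{-1/s-C\eps}$ outside a negligible event. Property (P2) then yields
\[
\Pm_E(k=1)\le N^{-c}+C\omega N^{1/s+C\eps+C\kappa}.
\]
For small $\eps$ and $\kappa$ this is a negative power of $N$, and Eq.~(\ref{pairs}) gives
$\mathcal C(\omega)\le N^{-c'}$. In both regimes the parameters can be chosen uniformly for $a$ in a compact
subset of the stated range. This completes the proof of Theorem 1. \hfill$\square$

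\end{document}
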